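\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\msc}{m_{\mathrm{sc}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\ms}{\mathsf{s}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Bulk Universality Near and Beyond the Edge]{Bulk Universality Near and Beyond the Spectral Edge for Wigner Matrices With Few Moments}
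\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how far toward, and past, the spectral edge the bulk universality of an $N\times N$ real Wigner matrix with few moments persists. For generalized Wigner matrices with $2+\varepsilon$ moments, we prove that the correlation functions converge to those of the GOE whenever $2-|E|\ge N^{-\varepsilon/3+\tau}$, for any $\tau>0$, and that the exponent $\varepsilon/3$ is optimal. For entries with a power-law tail of index $\alpha\in(2,4)$, GOE statistics can extend outside the support of the semicircle law. They hold at every bounded energy if $\alpha<3$. If $3<\alpha<10/3$, they hold through the edge and up to a transition at $|E|-2\approx N^{6-2\alpha}$, beyond which the statistics are Poisson.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Wigner--Dyson--Mehta conjecture predicts that the local eigenvalue statistics of a Wigner matrix depend only on its symmetry class. For real generalized Wigner matrices whose entries have $2+\varepsilon$ moments, Aggarwal \cite{Agg} confirmed this at every energy in a fixed compact subset of $(-2,2)$. The energy cannot be arbitrary, since for power-law tails of index less than four the largest eigenvalues leave $[-2,2]$ and form a Poisson process \cite{ABP}. Polynomially many eigenvalues lie between these two regimes, and neither result describes them.

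In this paper we find the optimal range of energies, up to factors $N^{\tau}$, in the correlation function theorem of \cite{Agg}. For power-law tails we also locate the transition from GOE to Poisson statistics at bounded energies. The results are stated in Section \ref{s:results} and compared with earlier work in Section \ref{s:context}. The underlying local law is stated in Section \ref{s:locallaw}.

\subsection{The Model and Results}\label{s:results}

\begin{definition}\label{d:gen}
Let $H=\{h_{ij}\}$ be an $N\times N$ real symmetric matrix whose upper triangular entries are independent and centered, with variances $s_{ij}$. We call $H$ a \emph{generalized Wigner matrix with exponent $\varepsilon\in(0,2]$} if there are constants $c_1,C_1>0$ such that, for all $i,j$,
\[
c_1\le Ns_{ij}\le C_1,\qquad \Big|\sum_{k}s_{ik}-1\Big|\le C_1N^{-\varepsilon/2},\qquad \E|\sqrt N h_{ij}|^{2+\varepsilon}\le C_1 .
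\]
\end{definition}

\begin{definition}\label{d:pow}
A generalized Wigner matrix is a \emph{power-law Wigner matrix of index $\alpha\in(2,4)$} if $\PP[\sqrt N|h_{ij}|>x]\le C_1x^{-\alpha}$ for all $i,j$ and $x>0$, and its off-diagonal entries satisfy the following. The variables $\sqrt Nh_{ij}$ have a common law of variance one, which on $\{\pm x\ge C_1\}$ has a density
\[
\alpha|x|^{-\alpha-1}\big(\fc_\pm+O(|x|^{-\delta})\big),\qquad \fc=\fc_++\fc_-\in[c_1,C_1],
\]
for a constant $\delta>0$. The law may depend on $N$.
\end{definition}

Student and centered Pareto entries are examples. Let $\lambda_1,\dots,\lambda_N$ be the eigenvalues of $H$.

\begin{definition}
Given $E=E_N$ and $\rho=\rho_N>0$, put $x_i=N\rho(\lambda_i-E)$. We say that $H$ has \emph{GOE statistics at $E$ with density $\rho/\pi$} if, for every $k$ and $F\in C_c^\infty(\mathbb R^k)$, the quantity $\E\sum F(x_{i_1},\dots,x_{i_k})$, summed over distinct indices, has the same limit as for the GOE with $E=0$ and $\rho=1$. We say that it has \emph{Poisson statistics} there if $\sum_i\delta_{x_i}$ converges in law, in the vague topology, to a Poisson process of intensity $1/\pi$.
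\end{definition}

\begin{thm}\label{t:gen}
Fix $\varepsilon\in(0,2]$ and $\tau>0$, and let $H$ be a generalized Wigner matrix with exponent $\varepsilon$. If $|E|\le 2-N^{-\varepsilon/3+\tau}$, then $H$ has GOE statistics at $E$ with density $\sqrt{4-E^2}/2\pi$.
\end{thm}

This contains \cite[Theorem 1.7]{Agg}, where $2-|E|$ is bounded below by a constant. For $\varepsilon=2$ it reaches the edge scale $N^{-2/3}$. The exponent is also optimal for every smaller $\varepsilon$.

\begin{prop}\label{p:opt}
For each $\varepsilon\in(0,2)$, there are generalized Wigner matrices with exponent $\varepsilon$ and energies $0\le E\le2-N^{-\varepsilon/3}$ for which the conclusion of Theorem \ref{t:gen} fails.
\end{prop}

For power-law tails one can go further, after correcting the density. Let $\msc(z)$ be the Stieltjes transform of the semicircle law, and define
\begin{equation}\label{e:m}
\Psi(z)=\frac{\pi\alpha\fc\,N^{1-\alpha/2}}{2|\sin(\pi\alpha/2)|}\big(-\ii\msc(z)\big)^\alpha,\qquad D(z)=z^2-4-4\Psi(z),\qquad m(z)=\frac{-z+\sqrt{D(z)}}2 .
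\end{equation}
Here the power is the principal one and $\Im\sqrt D>0$. Thus $m^2+zm+1+\Psi=0$. Put $\rho(z)=\Im m(z)$, using boundary values for real $z$. At a fixed energy $|E|>2$,
\[
\frac{\rho(E)}\pi=(1+o(1))\,\frac{\alpha\fc\,|\msc(E)|^\alpha}{2\sqrt{E^2-4}}\,N^{1-\alpha/2}.
\]

\begin{thm}\label{t:pow}
Fix $\tau>0$, let $H$ be a power-law Wigner matrix of index $\alpha$, and let $E=E_N$ be bounded.
\begin{enumerate}
\item $H$ has GOE statistics at $E$ with density $\rho(E)/\pi$ in each of the following cases:
\[
2<\alpha<3;\qquad 3\le\alpha<\tfrac{10}3\text{ and }|E|\le2+N^{6-2\alpha-\tau};\qquad \alpha\ge\tfrac{10}3\text{ and }|E|\le 2-N^{-2/3+\tau}.
\]
\item If $|E|\ge2+N^{\max\{6-2\alpha,\,\alpha-4\}+\tau}$, then $H$ has Poisson statistics at $E$ with density $\rho(E)/\pi$.
\end{enumerate}
\end{thm}

In particular, at a fixed energy outside $[-2,2]$ the statistics are GOE for $\alpha<3$ and Poisson for $\alpha>3$. At the edge $E=2$ itself, they are those of the GOE \emph{bulk} for every $\alpha<10/3$.

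\begin{rem}
We do not treat the critical windows between the two parts of Theorem \ref{t:pow}. For $\alpha\ge10/3$ the omitted range contains the edge, together with the interval $[2+N^{-2/3+\tau},2+N^{\alpha-4-\tau}]$, to which $N\rho$ assigns mass $o(1)$. We also do not treat energies tending to infinity, and we do not extend the theorem of \cite{Agg} on gaps with a fixed index.
\end{rem}

\subsection{Context}\label{s:context}

We refer to \cite{EY} for the history of bulk universality and for the three-step strategy, which we follow. The moment assumption was lowered to $4+\varepsilon$ in \cite{EKYY} and to $2+\varepsilon$ in \cite{Agg}. For stable entries, GOE statistics were proved in \cite{ALY}, and a mobility edge was studied in \cite{ABL}. More recently, the loop equation criterion of \cite{BH} has led to bulk universality for very sparse graphs \cite{HK,BCHHK}. All of these universality results concern energies at which the limiting density is positive. Tracy--Widom fluctuations of the largest eigenvalue essentially require four moments \cite{LY}. To our knowledge, the local statistics in the ranges added by Theorems \ref{t:gen} and \ref{t:pow} have not been determined before.

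The exponent $3$ has a simple heuristic explanation. An entry of size $x>1$ creates eigenvalues near $\pm(x+x^{-1})$ \cite{BBP}. There are about $n=N^{2-\alpha/2}$ such entries, and the resulting states are coupled by matrix elements of size $N^{-1/2}$. This resembles the Rosenzweig--Porter model \cite{KKCA,vSW}, whose levels repel when the coupling exceeds the spacing $n^{-1}$, that is, when $\alpha<3$.

Several tools are borrowed. The recursive moment estimate follows \cite{LS}, and fractional-power corrections like $\Psi$ appear in \cite{BM}. The continuity estimate is a variant of those in \cite{BY,Agg}, and the idea of perturbing only the small entries comes from \cite{ALY}. The Poisson limit uses spectral averaging, in the spirit of \cite{Min}. The source of GOE statistics is the theorem of Landon, Sosoe and Yau \cite{LSY}.

\subsection{The Local Law}\label{s:locallaw}

We treat two cases in parallel. In \emph{case G}, the matrix is as in Definition \ref{d:gen}; we set $q=N^{-\varepsilon/2}$ and take $\Psi=0$ in \eqref{e:m}, so $m=\msc$. In \emph{case P}, it is as in Definition \ref{d:pow}, and $q=N^{1-\alpha/2}$. For $z=E+\ii\eta$ let
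\[
G=(H-z)^{-1},\qquad m_N=N^{-1}\Tr G,\qquad \beta=|D(z)|^{1/2},\qquad K=N\eta\rho(z),
\]
\[
\mathscr D_\tau=\big\{z:\ |E|\le\tau^{-1},\ 0<\eta\le1,\ K\ge N^\tau,\ N\rho^2\beta\ge N^\tau\big\}.
\]
An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(N^{-A})$ for every $A$.

\begin{thm}\label{t:local}
For each $\tau>0$ there is $c>0$ such that, w.o.p., $|m_N(z)-m(z)|\le N^{-c}\rho(z)$ for all $z\in\mathscr D_\tau$. In case G we assume in addition that $|E|\le2-N^{-\varepsilon/3+\tau}$.
\end{thm}

The error is small compared with the density, even when the density is polynomially small.

\section{Outline of the Proof and Resolvent Estimates}\label{s:prelim}

Near and beyond the edge some entries of $G$ are as large as $\rho^{-1}$, so we do not prove an entrywise law. Instead we show in this section that their mean square stays bounded. In Section \ref{s:exp} we expand in one entry of $H$ at a time. This gives Theorem \ref{t:local} in Section \ref{s:proofloc}. In Section \ref{s:univ} we show that $N\rho^2\beta\gg1$ implies GOE statistics. Since the theorem of \cite{LSY} requires a density of order one, we apply it to a much smaller matrix, obtained by a Schur complement. In Section \ref{s:poisson} the same expansion yields the Poisson limit.

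The letters $c,C$ denote positive constants that may change between lines, and $N$ is large. Exceptional events of probability $O(N^{-A})$ contribute negligibly to all expectations below, and we discard them without comment. In both cases $q\ge N^{-1}$ and
\begin{equation}\label{e:mom}
N\E\min\{h_{ab}^2,h_{ab}^4\}\le Cq,\qquad N\E\min\{h_{ab}^2,|h_{ab}|^3\}\le C\sqrt q .
\end{equation}

\subsection{Deterministic Estimates}

\begin{lem}\label{l:det}
Let $E$ be bounded, $0\le\eta\le1$ and $\kappa=||E|-2|$. Put $\bar q=0$ in case G and $\bar q=q$ in case P. Then $|m-\msc|\le C\sqrt q$, $\rho\le\beta/2$, and
\[
\beta^2\asymp\kappa+\eta+\bar q,\qquad \rho\asymp\beta\ \text{ if }|E|\le2,\qquad \rho\beta\asymp\eta+\bar q\ \text{ if }|E|\ge2 .
\]
\end{lem}

\begin{proof}
We may assume $E\ge0$. Near $[2,\infty)$ the argument of $-\ii\msc$ is close to $\pi/2$. As $\sin(\pi\alpha/2)<0$, we have $-\Im\Psi\asymp|\Psi|\asymp\bar q$ there. For $|z-2|\le c$ it follows that $\Im D\asymp\eta+\bar q$, while $\Re D=(E-2)(E+2)+O(\eta^2+\bar q)$, and the claims follow by taking the square root. For $|z-2|\ge c$, use $m=\msc-\Psi/\sqrt{z^2-4}+O(\bar q^2)$.
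\end{proof}

Until the end of Section \ref{s:exp} we fix $z\in\mathscr D_\tau$ with $q\le C\rho\beta$. This holds in the setting of Theorem \ref{t:local}. We have $\sqrt q\le C\beta$ and $N\rho^2\ge cN^\tau$. Put
\[
\nu^2=\frac{\rho}{N\eta}=\frac{\rho^2}K\ge\frac cN .
\]

\subsection{Bounds on the Resolvent}

Write $\av\cdot$ for the average over indices $a$, or over pairs $e=\{a,b\}$ with $a\ne b$. Let $v_a=\sum_bs_{ab}G_{bb}$, where in this sum $s_{aa}$ is replaced by $N^{-1}$. In case P we then have $v_a=m_N$. For a small constant $c_0$, define
\[
\Lambda=|m_N-m|+\max_a|v_a-m|,\qquad \Omega_j=\{\Lambda\le jc_0\rho\}\quad(1\le j\le4).
\]
Let $G^{(I)}$ be the resolvent of $H$ with the rows and columns in $I$ removed, and let $G_I$ be the $I\times I$ block of $G$. We have $G_{bb}-G^{(a)}_{bb}=G_{ab}^2/G_{aa}$, and Ward's identity gives $\sum_b|G_{ab}|^2=\Im G_{aa}/\eta$. Hence changing one row and column of $H$ changes $\Lambda$ by at most $C/N\eta=C\rho/K$.

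\begin{lem}\label{l:lower}
W.o.p., if $\Im m_N\ge\rho/4$, then $\Im(-G_I^{-1})\ge c\rho$ for all $I$ with $|I|\le2$. The same holds for each $G^{(a)}$. The matrix $\Im(-G_I^{-1})$ does not depend on the $I\times I$ block of $H$.
\end{lem}

\begin{proof}
Let $h$ be the $I^c\times I$ block of $H$ and $Y=\Im G^{(I)}$. By the Schur complement formula, $\Im(-G_I^{-1})=\eta+h^TYh$. Condition on $Y$; we may assume $\Tr Y\ge N\rho/8$, and $\|Y\|\le\eta^{-1}$. Fix a unit vector $u\in\mathbb R^I$ and $a\in I$ with $u_a^2\ge1/2$.

For a large constant $L$, let $J=\{j\notin I:|h_{aj}|\le LN^{-1/2}\}$. Chernoff's bound gives $\sum_{j\in J}Y_{jj}\ge cN\rho$ with probability $1-e^{-cK}$. Condition on $J$ and on all entries except $(h_{aj})_{j\in J}$. These are independent, bounded by $LN^{-1/2}$, and have variances at least $c/N$. So $\|Y^{1/2}hu\|^2$ has conditional mean at least $c\rho$. The norm is convex and $\eta^{-1/2}$-Lipschitz in these entries. By Talagrand's inequality \cite{Tal}, its square is at least $c'\rho$ with probability $1-Ce^{-cK}$. Finally $\|h\|\le N^{A}$ with probability $1-O(N^{-A})$, so a net of polynomially many $u$ suffices.
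\end{proof}

Define $\gamma_a=1+(\Im G_{aa}/\rho)^{1/2}$ and $U=\eta G^2$. Since $\Im G_I=G_I^*\Im(-G_I^{-1})G_I$, Lemma \ref{l:lower} and Ward's identity give, on $\Omega_4$ and for all $a,b$,
\begin{equation}\label{e:gamma}
|G_{ab}|\le C\gamma_a\le C\rho^{-1},\qquad |U_{ab}|\le\rho\gamma_a\gamma_b,\qquad \av{\gamma_a^2}\le C,\qquad \av{|G_{ab}|^2+|U_{ab}|^2}\le C\nu^2 .
\end{equation}
Next write $-G_{aa}^{-1}=z+v_a+Z_a$, and put $\zeta^2=\av{\min\{1,|Z_a|^2\}}$.

\begin{lem}\label{l:profile}
On $\Omega_4$ we have $\av{|G_{aa}-m_N|}+\max_a|v_a-m_N|\le C(\zeta+q)$ and $|\av{G_{aa}v_a}-m_N^2|\le C(\zeta^2+q)$.
\end{lem}

\begin{proof}
Since $|z+\msc|\ge1$, we have $|z+v_a|\ge1-Cc_0$. Hence $|G_{aa}+(z+v_a)^{-1}|\le C\gamma_a\min\{1,|Z_a|\}$, which has average at most $C\zeta$. Let $\operatorname{osc}v=\max_{a,b}|v_a-v_b|$. Subtracting $c_1/N$ from each variance leaves a nonnegative matrix with row sums $1-c_1+O(q)$. Therefore
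\[
\operatorname{osc}v\le(1-c_1)(1-Cc_0)^{-2}\operatorname{osc}v+C(\zeta+q).
\]
For small $c_0$ this gives $\operatorname{osc}v\le C(\zeta+q)$. Also $\av{v_a}=m_N+O(q)$. The first claim follows, and the second is obtained by expanding $\av{(G_{aa}-m_N)(v_a-m_N)}$.
\end{proof}

\subsection{Dependence on One Entry}

Fix $e=\{a,b\}$ with $a\neq b$. Let $H(x)$ be $H$ with $h_e=h_{ab}=h_{ba}$ replaced by $x$. A superscript $0$ means evaluation at $H(0)$, and $\E_e,\PP_e$ refer to integration over $x=h_e$ alone. Put $\mu=\mu_e=(\gamma_a^0\gamma_b^0)^{1/2}$, and
\[
d(x)=\frac{\det(H(x)-z)}{\det(H(0)-z)}=(1+xG^0_{ab})^2-x^2G^0_{aa}G^0_{bb}=\Big(1-\frac x{x_+}\Big)\Big(1-\frac x{x_-}\Big),\qquad \ell=\log d .
\]
Then $\ell'(x)=2G_{ab}$ and $\ell''(x)=-2(G_{aa}G_{bb}+G_{ab}^2)$, both evaluated at $H(x)$.

The roots satisfy $((G^0_e)^{-1}+x_\pm\sigma)u=0$ for a unit vector $u$, where $\sigma=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Consequently
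\begin{equation}\label{e:root}
(\Im x_\pm)\,u^*\sigma u=u^*\Im\big(-(G_e^0)^{-1}\big)u\ge c\rho .
\end{equation}
Deforming $(G_e^0)^{-1}$ linearly to $-\ii$ shows that the roots lie in opposite half-planes. We label them so that $\pm\Im x_\pm\ge c\rho$. We have $|x_\pm|\ge c/\mu$ and $x_+^{-1}+x_-^{-1}=-2G_{ab}^0$. So for $|x|\le c/\mu$,
\begin{equation}\label{e:ell}
|\ell'(x)|\le C(|G^0_{ab}|+|x|\mu^2),\qquad |\ell''(x)|\le C\mu^2,\qquad |\ell'''(x)|\le C(|G^0_{ab}|\mu^2+|x|\mu^4).
\end{equation}
Differentiating $\ell$ in $z$ gives two formulas for $\cR(x)=\eta\Tr G(x)-\eta\Tr G(0)$, namely
\begin{equation}\label{e:R}
\cR(x)=-\frac{2U^0_{ab}x+Bx^2}{d(x)}=\sum_\pm\eta\,\partial_zx_\pm\Big(\frac1{x-x_\pm}+\frac1{x_\pm}\Big).
\end{equation}
Here $B=2U^0_{ab}G^0_{ab}-U^0_{aa}G^0_{bb}-U^0_{bb}G^0_{aa}$, so $|B|\le C\rho\mu^2(\gamma_a^0+\gamma_b^0)\le C\mu^2$.

Call a random variable $\sX\in[N^{-C},N^C]$ \emph{stable} if changing one row and column of $H$ changes it by at most a constant factor. For a nonnegative family $F$, write $F\preceq y$ if $\E[\av F\sX\one_{\Omega_3}]\le Cy\,\E\sX$ for every stable $\sX$.

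\begin{lem}\label{l:avg}
We have $\zeta^2\preceq q+\nu^2$, $\ \mu^4\preceq1$, $\ |G^0_{ab}|^2+|U^0_{ab}|^2\preceq\nu^2$, and $\|G^0_e-m_N\|\preceq\sqrt q+\nu$.
\end{lem}

\begin{proof}
The Schur complement formula gives
\[
Z_a=\sum_{j\ne k}h_{aj}G^{(a)}_{jk}h_{ak}+\sum_j(h_{aj}^2-s_{aj})G^{(a)}_{jj}-h_{aa}+O(\nu).
\]
Condition on the minor, which satisfies \eqref{e:gamma}. The first sum has variance $O(\nu^2)$. Outside an event of probability $O(q)$, all $|h_{aj}|\le1$. After this truncation the second sum has mean and variance $O(q)$, by \eqref{e:mom}. Stability of $\sX$ now gives the first claim.

The other quantities depend only on $H(0)$, up to an error $O(\nu)$ in $m_N$. Independently of $H(0)$, we have $|h_e|\le CN^{-1/2}$ with probability at least $1/2$. So we may restrict to this event, at the cost of a constant and of replacing $\Omega_3$ by $\Omega_4$. On it, $|h_e|\rho^{-1}=o(1)$. The resolvent identity and \eqref{e:gamma} then give $\gamma_a^0\asymp\gamma_a$ and
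\[
\|G^0_e-G_e\|+|U^0_{ab}-U_{ab}|\le CN^{-1/2}\gamma_a\gamma_b .
\]
Now apply \eqref{e:gamma} and Lemma \ref{l:profile}.
\end{proof}

\section{Expansion in a Single Entry}\label{s:exp}

Let $\varphi$ be a function of $H$. We assume that $\varphi$ vanishes outside $\Omega_2$, or else that $\Omega_2$ holds w.o.p. We call $\varphi$ \emph{admissible} if there are stable $A_0,A_1$ with $A_1\le CA_0$, and functions $\Upsilon_e$ of $H(0)$ with $\Upsilon_e^2\preceq\upsilon^2\le C$, such that:
\begin{enumerate}
\item $|\varphi|\le A_0$, and changing one entry of $H$ changes $\varphi$ by at most $A_1$;
\item $|\varphi(x)-\varphi(0)|\le A_1(|x|\Upsilon_e+x^2\mu^2)$ for $|x|\le c/\mu$, where $\varphi(x)=\varphi(H(x))$;
\item changing $h_{aa}$ from $0$ to $x$ changes $\varphi$ by at most $A_1|x|\gamma_a$ if $|x|\le c/\gamma_a$, with $\gamma_a$ evaluated at $h_{aa}=0$.
\end{enumerate}
Given thresholds $r=r_e\le c/\mu$ that depend only on $H(0)$, define
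\begin{align*}
\cA_e&=\E_e\big[\big(x\ell'(x)-x\ell'(0)-x^2\ell''(0)\big)\one_{|x|>r}\big],\qquad \cB_e=\E_e\big[x\ell'(x)\big(\varphi(x)-\varphi(0)\big)\one_{|x|>r}\big],\\
\mathcal C_e&=\mu^4\,\E_e[x^4\one_{|x|\le r}]+(N\rho^2)^{-1}\PP_e[|x|>r],\\
\cE&=\Big(\nu^2+\sqrt q\,\nu+\frac{\sqrt q}{N\rho}+q\one_{\text{case G}}\Big)\E A_0+(\nu+\sqrt q)\,\upsilon\,\E A_1 .
\end{align*}
All summands below are understood to be restricted to $\Omega_3$.

\begin{prop}\label{p:exp}
For admissible $\varphi$,
\[
\E\big[(m_N^2+zm_N+1)\varphi\big]=\frac1N\sum_e\E\big[\varphi(0)\cA_e+\cB_e+O(A_0\mathcal C_e)\big]+O(\cE).
\]
\end{prop}

\begin{proof}
Taking the trace of $(H-z)G=1$, we obtain
\[
m_N^2+zm_N+1=\frac1N\sum_e\big(h_e\ell'(h_e)-s_e\ell''(h_e)\big)+\av{h_{aa}G_{aa}}+m_N^2-\av{G_{aa}v_a}+O(\nu^2).
\]
The difference $m_N^2-\av{G_{aa}v_a}$ vanishes in case P. In case G it contributes $O(\cE)$, by Lemmas \ref{l:profile} and \ref{l:avg}.

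For the diagonal term, use $\E h_{aa}=0$ and split according to whether $|h_{aa}|\le c/\gamma_a$. On the first part, $G_{aa}\varphi$ differs from its value at $h_{aa}=0$ by $O(A_0|h_{aa}|\gamma_a^2)$. On the second, $|G_{aa}|\le C/\rho$ and $|h_{aa}|\le C\gamma_a^2\min\{h_{aa}^2,|h_{aa}|^3\}$. The contribution is thus $O(N^{-1}+\sqrt q/N\rho)\E A_0$, as in the proof of Lemma \ref{l:avg}.

Since $\E_ex=0$ and $\E_ex^2=s_e$, the quantity $\E_e[(x\ell'-s_e\ell'')\varphi]$ equals
\[
\varphi(0)\E_e\big[x\ell'(x)-x\ell'(0)-x^2\ell''(0)\big]+\E_e\big[x\ell'(x)(\varphi(x)-\varphi(0))\big]-s_e\E_e\big[\ell''(x)\varphi(x)-\ell''(0)\varphi(0)\big].
\]
On $|x|>r$ these three terms give $\varphi(0)\cA_e$, $\cB_e$ and $O(A_0\mathcal C_e)$, because $|\ell''|\le C\rho^{-2}$. On $|x|\le r$, by \eqref{e:ell}, \eqref{e:mom} and admissibility, their total is at most
\[
CA_0\mathcal C_e+\frac CN\Big(A_0\big(\sqrt q\,|G^0_{ab}|\mu^2+N^{-1}\mu^4\big)+A_1\Upsilon_e\big(|G^0_{ab}|+\sqrt q\,\mu^2\big)\Big).
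\]
Sum over $e$ and apply the Cauchy--Schwarz inequality and Lemma \ref{l:avg}.
\end{proof}

Take $r=c/\mu$. Since $|\ell'|\le C/\rho$, \eqref{e:mom} gives $|\cA_e|+\mathcal C_e\le Cq\mu^4/N\rho$ and $|\cB_e|\le CA_1q\mu^4/N\rho$. Hence
\begin{equation}\label{e:crude}
\big|\E[(m_N^2+zm_N+1)\varphi]\big|\le C\cE+Cq\rho^{-1}\E A_0 .
\end{equation}
In case P we can evaluate the contribution of the large entries. Suppose that $\rho+\sqrt q\le N^{-\delta_1}$ for a constant $\delta_1>0$. Let $\theta=N^{-\delta_2}$, where $\delta_2>0$ is any sufficiently small constant. Let $\delta_3>0$ be sufficiently small in terms of $\delta_2$. Call $e$ \emph{typical} if $\mu\le N^{\delta_3}$ and $\|G^0_e-\msc\|\le N^{-\delta_1/2}$.

\begin{prop}\label{p:tail}
In this setting, with $r=\theta$ on typical pairs, there is $c>0$ such that
\[
\E\big[(m_N^2+zm_N+1+\Psi)\varphi\big]=\frac1N\sum_e\E\big[\cB_e\one_{e\text{ typical}}\big]+O\big(\cE+N^{-c}q\,\E A_0\big).
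\]
Moreover $|\cB_e|\le CA_1\theta^{-\alpha}q\log N/N$ for typical $e$.
\end{prop}

\begin{proof}
Take $r=c/\mu$ on the other pairs. In all cases $r\sqrt N\to\infty$, so on $|x|>r$ the entry has a density bounded by $CqN^{-1}|x|^{-\alpha-1}$. Since $\ell'(x)=\sum_\pm(x-x_\pm)^{-1}$ and $|\Im x_\pm|\ge N^{-1}$,
\[
\E_e\big[|x\ell'(x)|\one_{|x|>r}\big]\le Cr^{-\alpha}q\log N/N .
\]
This proves the last claim. It also shows that an atypical pair contributes $O(A_0\mu^\alpha q\log N/N)$ to the sum in Proposition \ref{p:exp}. By Lemma \ref{l:avg} and Markov's inequality,
\[
\mu^\alpha\one_{e\text{ atypical}}\preceq N^{-(4-\alpha)\delta_3}+N^{\alpha\delta_3-\delta_1/2}.
\]
So these pairs are negligible. Here we used $\alpha<4$.

For a typical pair, $\mathcal C_e\le C(N^{4\delta_3}\theta^{4-\alpha}+N^{-\tau}\theta^{-\alpha})q/N\le N^{-1-c}q$, and
\[
\cA_e=\sum_\pm\E_e\Big[\frac{x^3\one_{|x|>\theta}}{x_\pm^2(x-x_\pm)}\Big].
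\]
Replacing the density by the exact power law costs $O(\theta^{-C}N^{-1-\delta/4}q\log N)$. The roots are within $O(N^{-\delta_1/2})$ of $\mp\msc^{-1}$. The root near $-\msc^{-1}$ has $u^*\sigma u$ close to $1$, so it is $x_+$ by \eqref{e:root}. The exact power law is analytic near the roots. Hence, by deforming the contour, each integral is Lipschitz in $x_\pm$ up to the boundary of its half-plane, with constant $C\theta^{-C}q/N$. Therefore
\[
\cA_e=-\frac{2\alpha\fc q}N\int_\theta^\infty\frac{\msc^4\,x^{3-\alpha}}{1-x^2\msc^2}\,dx+O(N^{-1-c}q)=-\frac2N\Psi(z)+O(N^{-1-c}q).
\]
The integral over $(0,\infty)$ is evaluated for $\msc\in\ii\mathbb R_+$ and then continued analytically. Finally, $\E_e|\varphi(x)-\varphi(0)|\le CA_1(N^{-1/2}\Upsilon_e+N^{-1}\mu^2)$, so we may replace $\varphi(0)$ by $\varphi$. Summing over the $\binom N2$ pairs completes the proof.
\end{proof}

\section{Proof of the Local Law}\label{s:proofloc}

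\begin{proof}[Proof of Theorem \ref{t:local}]
Fix $z$ and an integer $p\ge2$. Let $\chi$ be a Lipschitz cutoff in the variable $\Lambda/\rho$, equal to $1$ on $\Omega_1$ and to $0$ outside $\Omega_2$. Put
\[
u=\frac{m_N-m}\rho,\qquad X=\frac{\Lambda\chi}\rho,\qquad \sX=X+K^{-1},\qquad \varphi=\bar u\chi^2X^{2p-2}.
\]
Then $\sX$ is stable. The rank-two resolvent formula and Ward's identity show that, for $|x|\le c/\mu$, each $v_j$ and $m_N$ differ at $H(x)$ and $H(0)$ by at most
\[
\frac C{N\eta}\Big(|x|\big(\Im G^0_{aa}\Im G^0_{bb}\big)^{1/2}+x^2|G^0_{aa}G^0_{bb}|\Big)\le\frac{C\rho}K\big(|x|\rho\mu^2+x^2\mu^2\big).
\]
For a diagonal entry the corresponding bound is $C|x|\Im G_{aa}/N\eta$. So $\varphi$ is admissible, with $A_0=C\sX^{2p-1}$, $A_1=CK^{-1}\sX^{2p-2}$, $\Upsilon_e=\rho\mu^2$ and $\upsilon=\rho$. We claim that
\begin{equation}\label{e:rec}
\big|\E[(m_N^2+zm_N+1+\Psi)\varphi]\big|\le C_p\,\rho\beta\big(N^{-c}\E\sX^{2p-1}+N^{-2c}\E\sX^{2p-2}\big),
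\end{equation}
with $c$ independent of $p$. The term $\cE$ obeys this bound, because $\nu=\rho K^{-1/2}$, $\sqrt q\le C\beta$ and $N\rho^2\beta\ge N^\tau$. In case G we have $q\le CN^{-3\tau/2}\rho^3$, so \eqref{e:crude} gives \eqref{e:rec}. In case P take $\delta_1=(\alpha-2)/8$. If $\rho+\sqrt q>N^{-\delta_1}$, then $q\le CN^{-\delta_1}\rho^3$ and we use \eqref{e:crude} again. Otherwise we use Proposition \ref{p:tail}, with $\theta^{-\alpha}\le N^{\tau/2}$.

Now $m_N^2+zm_N+1+\Psi=\rho u(\sqrt D+\rho u)$, and $|\rho u|\le\beta/2$ on $\Omega_2$. So the left side of \eqref{e:rec} is at least $\frac12\rho\beta\,\E[|u|^2\chi^2X^{2p-2}]$. In case P, $\Lambda/\rho=2|u|$. In case G, Lemma \ref{l:profile} gives $\Lambda/\rho\le2|u|+C(\zeta+q)/\rho$, and $(\zeta+q)^2/\rho^2\preceq N^{-2c}$. In both cases,
\[
\E\sX^{2p}\le C_p\big(N^{-c}\E\sX^{2p-1}+N^{-2c}\E\sX^{2p-2}\big).
\]
Thus $\|\sX\|_{2p}\le C_pN^{-c}$ for every $p$. Consequently, w.o.p., $\Lambda/\rho\notin[N^{-c/2},c_0]$.

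By Lemma \ref{l:det}, the segment from $z\in\mathscr D_\tau$ to $E+\ii$ lies in $\mathscr D_{\tau/2}$. A union bound over a polynomially fine net gives the above gap, with slightly changed constants, on all these segments at once. At $\eta=1$ we have $\Lambda=o(1)$ w.o.p. Indeed, \cite[Theorem 1.11]{Agg} says that $G_{aa}$ is uniformly bounded and equals $\msc+o(1)$ for all but $o(N)$ indices, on a fixed segment of this line. Since $m_N$ and the $v_a$ are locally bounded analytic functions, Vitali's theorem extends this to all bounded $E$. Continuity in $\eta$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:opt}]
Let $q=N^{-\varepsilon/2}$, $\kappa=Lq^{2/3}$ for a large constant $L$, and $x_0=1+\sqrt\kappa$. Let each entry have a symmetric law, with $|h_{ij}|=x_0$ with probability $q/N$. Otherwise let $|h_{ij}|$ take the single value that makes the variance $1/N$. This satisfies Definition \ref{d:gen}.

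Consider $z=2-\kappa+\ii\eta$ with $\kappa N^{-\tau}\le\eta\le1$. As $\varepsilon<2$, these points lie in $\mathscr D_\tau$ for small $\tau$. With $\rho=\Im\msc$, we have $q\le CL^{-3/2}\rho^3$. Define
\[
\Psi_*(w)=\frac{q\,x_0^4w^4}{1-x_0^2w^2},\qquad P(w)=w^2+zw+1+\Psi_*(w).
\]
On the disc $|w-\msc|\le\rho/2$ we have $|\Psi_*|\le CL^{-3/2}\rho^2$ and $|\Psi_*'|\le CL^{-3/2}\rho$. So $P$ has a root
\[
m_*=\msc-\frac{\Psi_*(\msc)}{\sqrt{z^2-4}}\big(1+O(L^{-3/2})\big).
\]
For $|w-m_*|\le2c_0\rho$ we have $P(w)=(w-m_*)\sqrt{z^2-4}\,(1+O(c_0+L^{-3/2}))$.

We repeat the preceding proof with $m_*$ in place of $m$. Only the use of \eqref{e:crude} must be changed. In Proposition \ref{p:exp}, take $r=c/\mu$, which lies between the two values of $|h_e|$. If $\|G_e^0-m_N\|\le N^{-c}\rho$, with $m_N$ evaluated at $H(0)$, then direct computation gives $\cA_e=-2N^{-1}\Psi_*(m_N)+O(N^{-1-c}q/\rho)$. By Lemma \ref{l:avg}, the indicator of the remaining pairs is $\preceq N^{-c}$, and for them $|\cA_e|\le CqN^{-1}(\rho^{-1}+\mu^2)$. Also $|\cB_e|\le CA_1q/N\rho$ and $\mathcal C_e\le C(\mu^4N^{-2}+N^{-1-\tau}q)$. Since $q/\rho\le C\rho\beta$, we obtain \eqref{e:rec} with $P(m_N)$ on the left. Therefore $m_N=m_*+o(\rho)$ w.o.p.

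At $\eta=\kappa N^{-\tau}$, substituting $\msc=-1+\ii\sqrt\kappa+o(\sqrt\kappa)$ gives
\[
\E\Im m_N=\sqrt\kappa\,\big(1-\tfrac18L^{-3/2}+O(L^{-3})+o(1)\big).
\]
Suppose the conclusion of Theorem \ref{t:gen} held for every sequence of energies in $[2-2\kappa,2-\kappa/2]$. It would then hold uniformly there. Integrating the one-point function against the Poisson kernel would give $\E\Im m_N\ge(1-o(1))\sqrt\kappa$, a contradiction.
\end{proof}

\section{Universality of Local Statistics}\label{s:univ}

In this section we prove Theorem \ref{t:gen} and the first part of Theorem \ref{t:pow}. Write $\rho=\rho(E)$ and $\beta=\beta(E)$. By Lemma \ref{l:det}, the hypotheses of both results imply $N\rho^2\beta\ge N^\tau$, after decreasing $\tau$. Let $\tau_1>0$ be much smaller than $\tau$, and set
\[
\eta_0=\frac1{N\rho},\qquad T=N^{\tau_1},\qquad t=\frac T{N\rho^2}\le TN^{-\tau}\beta .
\]

We add a Gaussian component and compensate for it using only the small values of each entry. For $e=\{a,b\}$, let $\psi_e=(h_e-\bar h_e)\one_{|h_e|\le LN^{-1/2}}$. Here $L$ is a large constant and $\bar h_e$ is chosen so that $\E\psi_e=0$. Then $\E[\psi_eh_e]=\E\psi_e^2\asymp N^{-1}$. Let $W$ be an independent GOE matrix with off-diagonal variance $1$. For $0\le s\le t$ define
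\[
h_e(s)=h_e-\vartheta_e(s)\psi_e+\sqrt{s/N}\,W_e,\qquad (1-\vartheta_e(s))^2=1-\frac s{N\E\psi_e^2},
\]
with $\vartheta_e(0)=0$, and put $h_{aa}(s)=h_{aa}+\sqrt{s/N}\,W_{aa}$. The off-diagonal variances do not depend on $s$. Write $H_t=V+\sqrt{t/N}\,W$.

The matrices $H_s$ and $V/\sqrt{1-t}$ satisfy the same definition as $H$, with uniform constants. For the latter, $\fc$ changes by a factor $1+O(t)$. So Theorem \ref{t:local} applies to all of them. In particular, for each $\epsilon>0$ and each $s$, w.o.p.
\begin{equation}\label{e:count}
\sum_i(1+x_i^2)^{-1}\le N^\epsilon,
\end{equation}
where the $x_i=(\lambda_i-E)/\eta_0$ are the rescaled eigenvalues of $H_s$.

Fix $\phi_1,\dots,\phi_p\in C_c^\infty(\mathbb R)$ and put $\Phi(H)=\prod_{j}\sum_i\phi_j(x_i)$. By inclusion--exclusion and approximation by tensor products, it suffices to prove that $\E\Phi(H)$ has the GOE limit. We may let $\tau_1$ depend on $p$. The claim then follows from Propositions \ref{p:gauss} and \ref{p:compare} below.

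\subsection{Universality Under Gaussian Perturbations}

We use the following result.

\begin{prop}[{\cite[Theorem 2.2]{LSY}}]\label{p:LSY}
Fix $\epsilon>0$. Let $M$ be a deterministic $n\times n$ real symmetric matrix with $\|M\|\le n^C$. Suppose that $c\le n^{-1}\Im\Tr(M-w)^{-1}\le C$ whenever $|\Re w|\le R$ and $r\le\Im w\le10$, where $r\ge n^{\epsilon-1}$ and $R\le n^{-\epsilon}$. If $n^\epsilon r\le s\le n^{-\epsilon}R^2$, then $M+\sqrt s\,\mathrm{GOE}_n$ has GOE statistics at $0$. The density is that of the free convolution of the spectral measure of $M$ with the semicircle law of variance $s$.
\end{prop}

\begin{prop}\label{p:gauss}
$\E\Phi(H_t)$ converges to the GOE limit.
\end{prop}

\begin{proof}
Let $k=T^{100}$, where $\tau_1$ is so small that $k^2\le N^{\tau/2}$. Put
\[
b=\Re m(E)/\rho,\qquad \widehat V=(V-E-t\Re m(E))/\eta_0 .
\]
Then $\mathcal H=(H_t-E)/\eta_0=\widehat V+Tb+\sqrt T\,W$.

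\emph{Step 1: the spectrum of $\widehat V$.} We claim that w.o.p.
\begin{equation}\label{e:Vhat}
\Tr(\widehat V-w)^{-1}=b+\ii+o(1)\qquad\text{for }|w|\le k^2,\ \Im w\ge\sqrt T .
\end{equation}
Let $z'=(E+t\Re m(E)+\eta_0w)/\sqrt{1-t}$. Since $E+2\Re m(E)=O(\beta)$, we have $|z'-E|\le C(t\beta+k^2\eta_0)\le N^{-c}\beta^2$. Substitute $\sqrt{1-t}\,m(E)$ in the quadratic equation associated with $V/\sqrt{1-t}$ at $z'$. The result is
\[
\eta_0(w-\ii T)m(E)+O(\bar qN^{-c})=O(N^{-c}\rho\beta).
\]
The two roots of that equation are at distance of order $\beta$, and one has negative imaginary part. So the other is $\sqrt{1-t}\,m(E)+o(\rho)$. Theorem \ref{t:local} now gives \eqref{e:Vhat}.

Condition on $V$. By the orthogonal invariance of $W$, we may assume $\widehat V=\operatorname{diag}(y_j)$. By \eqref{e:Vhat}, each subinterval of $[-2k,2k]$ of length $l\ge T$ contains between $cl$ and $Cl$ of the $y_j$. Let $I=\{j:|y_j|\le k\}$, $J=I^c$ and $n=|I|\asymp k$. Taking $w=\ii k$ in \eqref{e:Vhat} gives
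\begin{equation}\label{e:far}
\sum_{j\in J}y_j^{-1}=b+O(1),\qquad \sum_{j\in J}y_j^{-2}\le Ck^{-1},\qquad \sum_{j\in J}y_j^{-4}\le Ck^{-3}.
\end{equation}

\emph{Step 2: the far block.} We show that w.o.p. $R=\mathcal H_{JJ}^{-1}$ satisfies
\begin{equation}\label{e:Rfar}
\Tr R=b+O(1),\qquad \Tr R^2\le Ck^{-1},\qquad \|R\|\le Ck^{-3/4}.
\end{equation}
Let $B(s)$ be a symmetric matrix Brownian motion with $B(T)=\sqrt T\,W_{JJ}$. Put $R_s=(\widehat V_{JJ}+sb+B(s))^{-1}$ and $p_j=\Tr R_s^j$. By It\^o's formula, the drifts of $p_1,p_2,p_4$ are, respectively,
\[
(p_1-b)p_2+p_3,\qquad 2(p_1-b)p_3+p_2^2+3p_4,\qquad 4(p_1-b)p_5+4p_2p_4+2p_3^2+10p_6 .
\]
The quadratic variation of $p_j$ grows at rate $2j^2p_{2j+2}$. Stop when one of $|p_1-b|$, $p_2$, $p_4$ reaches twice its bound in \eqref{e:far}. Until then $\|R_s\|\le Ck^{-3/4}$. So, relative to these three bounds, each drift is $O(k^{-3/4})$ and each quadratic variation rate is $O(k^{-3/2})$. As $T\ll k^{3/4}$, w.o.p. the process is not stopped before time $T$. This proves \eqref{e:Rfar}.

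\emph{Step 3: reduction to the near block.} For real $|w|\le T$, consider the Schur complement
\[
\mathcal F(w)=\mathcal H_{II}-w-TW_{IJ}(\mathcal H_{JJ}-w)^{-1}W_{JI}.
\]
The Gaussian matrix $W_{JI}$ is independent of $R$. So w.o.p.
\[
\|RW_{JI}\|^2\le C(\Tr R^2+k\|R\|^2)\le Ck^{-1/2},
\]
and therefore $\|\mathcal F(w)-\mathcal F(0)+w\|\le CT^2k^{-1/2}$. The number of eigenvalues of $\mathcal H$ below $w$ is the number of negative eigenvalues of $\mathcal F(w)$ plus a number that does not depend on $w$. Hence the eigenvalues of $\mathcal H$ in a bounded interval agree with those of $\mathcal F(0)$ up to $CT^2k^{-1/2}$. In view of \eqref{e:count}, we may replace $\mathcal H$ by $\mathcal F(0)$ in $\Phi$.

We have $\mathcal F(0)=V'+\sqrt T\,W_{II}$, where $V'$ is independent of $W_{II}$. By \eqref{e:Rfar} and concentration of Gaussian quadratic forms, w.o.p.
\[
V'=\widehat V_{II}+a+Q,\qquad a=T(b-\Tr R)=O(T),\qquad \max_{i,j}|Q_{ij}|\le T^2k^{-1/2}.
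\]
Let $G_0=(\widehat V_{II}+a-w)^{-1}$ with $\Im w\ge\sqrt T$. Then $\Tr|G_0|\le C\log k$, so the Hilbert--Schmidt norm of $|G_0|^{1/2}Q|G_0|^{1/2}$ is $O(T^2k^{-1/2}\log k)$. The Neumann series gives $\Tr(V'-w)^{-1}=\Tr G_0+o(1)$.

For $|w|\le2k^{9/10}$, the indices in $J$ contribute $o(1)$ to the imaginary part of \eqref{e:Vhat}, by \eqref{e:far}. So $\Im\Tr(V'-w)^{-1}=1+o(1)$ for $|w|\le k^{9/10}$ and $\Im w\ge\sqrt T$. The counting bounds of Step 1 show that this quantity is of order one for $|\Re w|\le k^{9/10}/2$ and $\sqrt T\le\Im w\le10n$.

Thus Proposition \ref{p:LSY} applies to $M=V'/n$, with $r=\sqrt T/n$, $s=T/n$ and $R\asymp k^{-1/10}$. The free convolution density at $0$ is $\pi^{-1}\Im\Tr(V'-w)^{-1}$, where $w$ is the unique solution of $w=T\Tr(V'-w)^{-1}$ in the upper half-plane \cite{Bia}. This map sends the box $\{|\Re w|\le T^2,\ T/2\le\Im w\le2T\}$ into itself, so the solution lies in that box. The density is therefore $(1+o(1))/\pi$, as required.
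\end{proof}

\subsection{Comparing $H$ and $H_t$}

\begin{prop}\label{p:compare}
If $\tau_1$ is small enough, then $\E\Phi(H_t)-\E\Phi(H)\to0$.
\end{prop}

\begin{proof}
Convolving $\phi_j$ with the Poisson kernel of height $T^{-1}$ changes it by $O(T^{-1}(1+x^2)^{-1})$. By \eqref{e:count}, it thus suffices to compare the expectations of
\[
f=\prod_{j=1}^p\eta_0\Im\Tr G(z_j),\qquad z_j=E+\eta_0(u_j+\ii T^{-1}),
\]
uniformly in bounded $u_j$, with error $N^{-c}$. Write $\lesssim$ for an inequality up to a factor $T^C$, where $C$ depends on $p$ but not on $\tau_1$.

Define $\gamma_a$ and $\mu$ for $H_s$ at $E+\ii T\eta_0$. There $\Omega_1$ holds w.o.p., and $\E\av{\mu^4}\le C$. Harnack's inequality, applied to $\Im G$ and $\Im(-G_e^{-1})$, transfers Lemma \ref{l:lower} and the first two bounds in \eqref{e:gamma} to the $z_j$, up to factors $T^C$. It also shows that each factor of $f$ is $\lesssim1$.

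Regard $f$ as a function of one off-diagonal entry $x$, and let $r=T^{-C}/\mu$ with $C$ large. Note that $r\gtrsim\rho$, so $r\ge N^{-1/2+c}$. Let $|x|\le r$. We have
\[
|(1/d)'|\lesssim|G^0_{ab}|+|x|\mu^2,\qquad |(1/d)^{(j)}|\lesssim\mu^j,\qquad (\gamma_a^0+\gamma_b^0)|G^0_{ab}|\lesssim\mu^2 .
\]
The first formula in \eqref{e:R} therefore gives $|\cR'|\lesssim\mu^2(\rho+|x|)\lesssim\mu$, $|\cR''|\lesssim\mu^2$ and $|\cR'''|\lesssim\mu^4(\rho+|x|)$. Hence
\begin{equation}\label{e:f3}
|f''(0)|\lesssim\mu^2,\qquad |f'''(x)|\lesssim\mu^4(\rho+|x|)\quad\text{for }|x|\le r .
\end{equation}
For general $x$, use the second formula in \eqref{e:R}. The functions $\pm x_\pm(z)$ preserve the upper half-plane, so $\eta|\partial_zx_\pm|\le|\Im x_\pm|$ by the Schwarz--Pick lemma. Thus
\begin{equation}\label{e:f2}
|f''(x)|\lesssim\sum_{j,\pm}|x-x_\pm(z_j)|^{-2}\lesssim\rho^{-2}.
\end{equation}

By Gaussian integration by parts, the entry $e$ contributes
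\[
\frac1{2N}\E f''(h_e(s))-\vartheta_e'(s)\,\E\big[\psi_ef'(h_e(s))\big]
\]
to $\partial_s\E f(H_s)$. We have $\E\psi_e=0$ and $\vartheta_e'\,\E[\psi_eh_e(s)]=1/2N$, so the terms $f'(0)$ and $f''(0)$ cancel. Where $\psi_e\ne0$, we have $|h_e(s)|\lesssim N^{-1/2}$ w.o.p. By \eqref{e:f3}, the contribution of $e$ is therefore
\[
\lesssim\frac1N\E\Big[\mu^4\big(\rho N^{-1/2}+N^{-1}\big)+\E_e\big[(|f''(x)|+\mu^2)\one_{|x|>r}\big]\Big].
\]
The first term sums over $e$ to $O(\rho\sqrt N)$. In case G the second sums to $\lesssim q\rho^{-2}\le C$, by \eqref{e:f2} and \eqref{e:mom}.

In case P we integrate \eqref{e:f2} against the density, which is at most $CqN^{-1}r^{-\alpha-1}$ on $|x|>r$. The second term then sums to
\[
\lesssim q\rho^{-1}\E\av{\mu^{\alpha+1}}\lesssim q\rho^{-1-\max\{\alpha-3,0\}} .
\]
For $\alpha\le3$ this is bounded, as $q\le C\rho\beta$. For $\alpha>3$ it equals $(N\rho^2)^{1-\alpha/2}\le1$.

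Finally, the diagonal entries contribute $\lesssim\E\av{\gamma_a^2}\le C$, by \eqref{e:gamma}. Integrating over $s\le t$ gives
\[
|\E f(H_t)-\E f(H)|\lesssim t\rho\sqrt N\lesssim(N\rho^2)^{-1/2}\le CN^{-\tau/2}.
\]
This is $O(N^{-c})$, including the hidden powers of $T$, once $\tau_1$ is small.
\end{proof}

\section{Poisson Statistics}\label{s:poisson}

We now prove the second part of Theorem \ref{t:pow}. Replacing $H$ by $-H$ if necessary, assume $E>2$, and put $\kappa=E-2$. Let $\rho_0=\rho(E)$ and $\eta_0=1/N\rho_0$. The hypothesis gives $\kappa\ge qN^\tau$, so $\beta\asymp\sqrt\kappa$ and $\eta_0\asymp\beta/Nq$. It then gives
\begin{equation}\label{e:scales}
\frac q{\eta_0}\asymp\frac{Nq^2}\beta\le CN^{-\tau/2},\qquad \frac{\eta_0}\kappa\asymp\frac1{Nq\beta}\le CN^{-\tau/2}.
\end{equation}
For fixed $w$ in the upper half-plane, put
\[
z_w=E+\eta_0w,\qquad \ms(w)=\frac{m_N(z_w)-\msc(z_w)}{\rho_0}.
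\]
At $z_w$ we have $\rho\asymp\eta_0/\beta\asymp1/Nq$ and $K\asymp N\rho^2\beta\asymp\eta_0/q$. So the microscopic points $z_w$ lie in $\mathscr D_{\tau/4}$, and $\Omega_1$ holds there w.o.p. Moreover $\nu^2\asymp1/N\beta\le CN^{-\tau/2}q$.

Let $\varphi$ be a bounded Lipschitz function of finitely many $\ms(w_l)$. By \eqref{e:R} and Harnack's inequality, it is admissible with $A_0=A_1=C$, $\Upsilon_e=\sum_l|U^0_{ab}(z_{w_l})|$ and $\upsilon=\nu$. Hence $\cE\le N^{-c}q$. We also have, w.o.p.,
\[
m_N^2+z_wm_N+1=\rho_0\ms\big(\sqrt{z_w^2-4}+\rho_0\ms\big)=\rho_0\sqrt{E^2-4}\;\ms(w)\big(1+O(N^{-\tau/2})\big),
\]
and
\[
\rho_0\sqrt{E^2-4}=(1+o(1))|\Im\Psi(E)|=(1+o(1))\tfrac\pi2\alpha\fc q|\msc(E)|^\alpha .
\]
Proposition \ref{p:tail} with $\varphi=\bar\ms(1+|\ms|^2)^{-1/2}$ gives $\E|\ms(w)|\le C\theta^{-\alpha}\log N$. Since $\delta_2$ may be taken small, the factor $1+O(N^{-\tau/2})$ can be dropped. So, for all $\varphi$ as above,
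\begin{equation}\label{e:mecke}
\E[\ms(w)\varphi]=\big(\cot(\pi\alpha/2)+\ii\big)\E\varphi+\frac1{N\rho_0\sqrt{E^2-4}}\sum_e\E[\cB_e\one_{e\text{ typical}}]+o(1).
\end{equation}

\subsection{Motion of the Roots}

\begin{lem}\label{l:affine}
There is $c>0$, independent of $\delta_2$, such that for each $e$ the following holds outside an event of probability $N^{-c}$ that depends only on $H(0)$. If $e$ is typical, then there are real $\xi_\pm=\pm|\msc(E)|^{-1}+o(1)$ and $b_\pm\in[N^{-1},N^{-c}]$ such that
\[
x_\pm(z_w)=\xi_\pm\pm b_\pm(w+o(1))
\]
locally uniformly in $w$.
\end{lem}

\begin{proof}
Let $\mathcal G(z)=-G^0_e(z)^{-1}$. By the Schur complement formula, this is $z$ plus a real constant plus the Stieltjes transform of a positive $2\times2$ matrix measure. The matrix $\Gamma(\eta)=\Im\mathcal G(E+\ii\eta)/\eta$ is decreasing in $\eta$. Let $L=N^{\tau/8}$. Average over rows $a$ and $b$, and use Theorem \ref{t:local} and \eqref{e:scales}. For both $\eta=\eta_0$ and $\eta=L\eta_0$, the conditional mean of $\Tr\Gamma(\eta)$ is
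\[
2+\frac2{N\eta}\Im\Tr G^{(e)}(E+\ii\eta)=2+2\msc'(E)\big(1+O(N^{-c})\big),
\]
where $\msc'(E)\asymp\beta^{-1}$. Put $\Gamma=\Gamma(\eta_0)$. By Markov's inequality and Lemma \ref{l:lower}, for a small $c'>0$ and with probability $1-O(N^{-c'})$,
\[
\|\Gamma-\Gamma(L\eta_0)\|\le N^{-c'}\beta^{-1},\qquad c\beta^{-1}\le\Gamma\le N^{c'}\beta^{-1}.
\]
For $w$ in a compact subset of the upper half-plane and real $y$,
\[
\Big|\frac1{(y-w)^2}-\frac1{y^2+1}\Big|\le C\Big(\frac1{y^2+1}-\frac1{y^2+L^2}\Big)+\frac C{L(y^2+1)}.
\]
Integrating against the matrix measure gives $\mathcal G'(z_w)=\Gamma+o(\beta^{-1})$. Hence
\[
\mathcal G(z_w)=\Re\mathcal G(z_\ii)+\eta_0w\Gamma+o(\eta_0/\beta).
\]
The $x_\pm$ are the roots of $\det(x\sigma-\mathcal G)$. For typical $e$ they are simple, with null vectors close to $u_\pm=(1,\pm1)/\sqrt2$. First-order perturbation theory about the real matrix $\Re\mathcal G(z_\ii)$ gives the claim, with $b_\pm=(1+o(1))\eta_0u_\pm^T\Gamma u_\pm$. The second-order error is $O(\eta_0^2\|\Gamma\|^2)=o(\eta_0/\beta)$, because $\eta_0/\beta\asymp N^{\alpha/2-2}$.
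\end{proof}

\subsection{Proof of the Poisson Limit}

Fix an integer $j>1/\tau$. Let $\mathscr R$ be the space of functions $\phi(y)=\Re\sum_lc_l(y-w_l)^{-1}$, with finitely many $w_l$ in the upper half-plane, that are $O(|y|^{-2j})$ at infinity. For $\phi\in\mathscr R$, by \eqref{e:scales},
\[
\Sigma:=\Re\sum_lc_l\ms(w_l)=\sum_i\phi(x_i)+O\big(N(\eta_0/\kappa)^{2j}\big)=\sum_i\phi(x_i)+o(1).
\]
Take $\varphi=e^{\ii u\Sigma}$ with $|u|\le1$. We evaluate $\cB_e$ for a typical pair that satisfies Lemma \ref{l:affine}. The other typical pairs are negligible, by the bound on $\cB_e$ in Proposition \ref{p:tail} with $\delta_2$ small.

Let $b=b_++b_-$. Outside fixed small neighborhoods of $\xi_\pm$, \eqref{e:R} gives $|\varphi(x)-\varphi(0)|\le Cb$. That region contributes $O(b\theta^{-\alpha}q/N)=o(q/N)$. Near $\xi_\pm$, substitute $x=\xi_\pm\pm b_\pm y$. By \eqref{e:R}, Lemma \ref{l:affine} and Cauchy's formula for $\partial_zx_\pm$, replacing $0$ by $x$ increases $\ms(w_l)$ by
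\[
(1+o(1))(y-w_l)^{-1}+O(b).
\]
So $\varphi(x)/\varphi(0)=e^{\ii u\phi(y)}+o((1+|y|)^{-1})+O(b)$. In the same region,
\[
x\ell'(x)\,|dx|=\Big(\frac{(1+o(1))|x|}{y-w}+O(b_\pm)\Big)\,dy .
\]
The errors $O(b)$ integrate to $O(b\log N)=o(1)$. Using the density of $h_e$ near $\xi_\pm$ and dominated convergence, we obtain
\[
\cB_e=\frac qN\varphi(0)\Big(\alpha\fc|\msc(E)|^\alpha\int_{\mathbb R}\frac{e^{\ii u\phi(y)}-1}{y-w}\,dy+o(1)\Big).
\]
All but a fraction $o(1)$ of the pairs are of this kind, and on average $\varphi(0)$ may be replaced by $\varphi$. Thus \eqref{e:mecke} becomes
\[
\E[\ms(w)\varphi]=\Big(\cot(\pi\alpha/2)+\ii+\frac1\pi\int_{\mathbb R}\frac{e^{\ii u\phi(y)}-1}{y-w}\,dy\Big)\E\varphi+o(1).
\]
Replacing $u$ by $-u$ and conjugating gives the corresponding formula for $\overline{\ms(w)}$. The decay of $\phi$ implies $\Re\sum_lc_l=0$, and $\pi^{-1}\int\phi=\Re\sum_l\ii c_l$. Taking the linear combination that defines $\Sigma$, we find
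\[
\partial_u\E e^{\ii u\Sigma}=\Big(\frac\ii\pi\int\phi(y)e^{\ii u\phi(y)}\,dy\Big)\E e^{\ii u\Sigma}+o(1),
\]
uniformly in $|u|\le1$. Therefore $\E\exp(\ii\sum_i\phi(x_i))$ converges to $\exp(\pi^{-1}\int(e^{\ii\phi}-1))$ for every $\phi\in\mathscr R$. This is the characteristic functional of the Poisson process of intensity $1/\pi$.

Finally, $\mathscr R$ contains $\phi_0=\prod_{l\le j}(y^2+l^2)^{-1}>0$, so $\sum_i\phi_0(x_i)$ is tight. Let $f\in C_c(\mathbb R)$ and $\epsilon>0$. Approximating $f/\phi_0$ uniformly by sums of Poisson kernels gives $\phi\in\mathscr R$ with $|f-\phi|\le\epsilon\phi_0$. The convergence therefore extends to $f$. This completes the proof of Theorem \ref{t:pow}. \qed

\end{document}
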